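\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Rigidity in Landau-Ginzburg Mirror Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

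\begin{abstract}
Let $f$ be any quasihomogeneous isolated singularity, invertible or not. We prove that a graded cohomological field theory whose ring is the Jacobi algebra of $f$ is a Saito-Givental theory of $f$ at all genera if and only if it is generically semisimple, and if and only if one four-point number for each indecomposable summand of $f$ is nonzero. We also characterize Saito-Givental theories without reference to $f$. For every invertible polynomial $W$, with no restriction on the weights, we deduce that any theory obeying the axioms of Fan, Jarvis and Ruan is the Saito-Givental theory of $W^T$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Landau-Ginzburg (LG) mirror symmetry compares two cohomological field theories (CohFTs) that come from singularities. The A-model is the FJRW theory \cite{FJR} of a quasihomogeneous polynomial $W$ with a group of symmetries. The B-model is the Saito-Givental theory of a second polynomial $f$, built from a primitive form \cite{S1} and Givental's higher genus formula \cite{G}.

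The standard mirror pairs are those of Berglund and H\"ubsch \cite{BH}. A quasihomogeneous polynomial with an isolated singularity is \emph{invertible} if it has as many monomials as variables. It is then given by a square matrix $E$, and so is its transpose:
\[
W=\sum_{i=1}^N\prod_{j=1}^N x_j^{E_{ij}},\qquad W^T=\sum_{j=1}^N\prod_{i=1}^N y_i^{E_{ij}}.
\]
Let $G_W$ be the group of all diagonal symmetries of $W$.

\begin{conjecture}\label{conj}
For invertible $W$, the FJRW theory of $(W,G_W)$ is isomorphic at all genera to a Saito-Givental theory of $W^T$.
\end{conjecture}

Krawitz \cite{K} identified the FJRW ring with the Jacobi algebra $\Jac(W^T)$ when $W$ has no chain variable of weight $1/2$. After work on singularities of small central charge \cite{JKV,FSZ,FJR,KSh,MS,LLSS}, He, Li, Shen and Webb \cite{HLSW} proved Conjecture \ref{conj} under the same hypothesis. He, Polishchuk, Shen and Vaintrob \cite{HPSV} removed the hypothesis for a different A-model, the matrix factorization CohFT of \cite{PV}. Smaller groups have recently been treated for ADE singularities \cite{B} and for $x^p+y^q$ \cite{pq}.

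The proofs in \cite{HLSW,HPSV} reduce the genus zero theory to a list of four-point correlators, by an analysis of the WDVV equations that is specific to invertible polynomials. They then evaluate every correlator on the list, and some of the evaluations depend on a particular construction of the virtual class \cite{Gu,CLL,PV}. We show that the passage from rings to all genera needs neither invertibility nor these evaluations.

Call a CohFT \emph{graded} if it satisfies the dimension axiom of FJRW theory; the precise definition is in Section \ref{sec-cohft}. Suppose its ring is $\Jac(f)$, and let $\omega$ be the top degree class that pairs to $1$ with the unit. For polynomials $\alpha,\beta,\gamma$ without constant term, the correlator $\langle\alpha,\beta,\gamma,\omega\rangle$ is a linear function $\ell(\alpha\beta\gamma)$ of their product. Our main result is the following.

\begin{theorem}\label{main}
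Let $f$ be a quasihomogeneous isolated singularity of multiplicity at least three, written as a sum $f_1\oplus\dots\oplus f_s$ of indecomposable polynomials in disjoint sets of variables. Let $\Lambda$ be a graded CohFT whose graded ring is $\Jac(f)$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For some primitive form $\zeta$, the theory $\Lambda$ is isomorphic at all genera to the Saito-Givental theory of $(f,\zeta)$.
\item $\Lambda$ is generically semisimple.
\item The numbers $\ell(f_1),\dots,\ell(f_s)$ are nonzero.
\end{enumerate}
\end{theorem}

The condition on the multiplicity costs nothing, because adding squares of new variables does not change the B-model. Some condition such as (c) is unavoidable: the topological field theory on $\Jac(f)$ is a graded CohFT with $\ell=0$. It is not even necessary to know $f$. By Theorem \ref{criterion}, a graded CohFT is a Saito-Givental theory exactly when it is generically semisimple and its ring is defined by relations of degree less than $1$.

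For invertible polynomials the method gives an axiomatic mirror theorem.

\begin{theorem}\label{main-inv}
Let $W$ be any invertible polynomial. Every CohFT on the state space of $(W,G_W)$ that satisfies the dimension, integer degree, concavity, index zero and sum axioms of \cite{FJR} is isomorphic at all genera to the Saito-Givental theory of $W^T$ for the standard good basis. In particular these axioms determine the theory up to isomorphism, and Conjecture \ref{conj} holds without exception.
\end{theorem}

The proofs have four main ingredients.
\begin{itemize}[leftmargin=*]
\item (Fourier transform): We restrict the quantum connection to the span of the ring generators. Relations of degree less than $1$ have a unique quantization. If the spectrum of the quantum ring is smooth, this produces a polynomial, its Brieskorn lattice and a good basis (Proposition \ref{brieskorn}).
\item (Unipotent orbits): The Hamiltonian vector fields of such relations have negative degree. Orbits of unipotent groups are closed, so a reduced spectrum is smooth (Proposition \ref{smooth}).
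\item (Splitting): Two distinct eigenvalues of a matrix of four-point numbers force $f$ to decompose (Lemma \ref{center}).
\item (Broad sectors): For a chain with a variable of weight $1/2$, the broad sectors form a maximal Cohen-Macaulay module over the narrow quantum ring. There is only one such module of the required rank (Proposition \ref{half}).
\end{itemize}

Several ideas are borrowed. Hertling \cite[Theorem 5.6]{H} showed that germs of F-manifolds with smooth spectrum are base spaces of unfoldings; that result concerns the multiplication and not the metric or the higher genus classes. The Poisson property of the spectrum appears in \cite{HMT}, and other smoothness results for Lagrangian varieties in \cite{SvS}. Four-point invariants are used to test smoothness of the spectrum in \cite{CMPS}. Recovering a mirror from a quantum $D$-module is familiar from toric geometry \cite{I}, and reconstruction from generators goes back to \cite{KM,HM}. Lemma \ref{center} is a weighted version of arguments of Mather-Yau \cite{MY} and Harrison \cite{Ha}. Axiomatic uniqueness in the $r$-spin case is in \cite{FSZ,PPZ}, and individual chains with a variable of weight $1/2$ were handled in \cite{FJR,LLSS}.

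We do not construct orbifold B-models. A graded FJRW theory that fails the criterion of Theorem \ref{criterion} has no mirror of the kind considered here.

\medskip
\noindent{\bf Outline.}
Section \ref{sec-review} recalls the two models. Section \ref{sec-main} gives the precise statements and reduces Theorem \ref{main} to them. In Section \ref{sec-recon} we reconstruct the B-model from four-point data, and in Section \ref{sec-ss} we relate these data to semisimplicity and to the summands of $f$. Section \ref{sec-comp} contains the few A-model computations that we need. Section \ref{sec-proof} proves Theorem \ref{main-inv}.

\section{A review of the two models}\label{sec-review}

\subsection{Graded cohomological field theories}\label{sec-cohft}
Our CohFTs \cite{KM} have a finite-dimensional even state space $H$ over $\CC$, a pairing $\eta$, a flat unit $\one$, and classes $\Lambda_{g,k}\colon H^{\otimes k}\to H^*(\Mbar_{g,k})$. We call $\Lambda$ \emph{graded}, of central charge $\hat c$, if $H$ is $\QQ_{\ge0}$-graded, its degree zero part is $\CC\one$, and $\Lambda_{g,k}(\alpha_1,\dots,\alpha_k)$ has complex degree $(g-1)\hat c+\sum\deg\alpha_i$.

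The genus zero correlators $\langle\alpha_1,\dots,\alpha_k\rangle=\int\Lambda_{0,k}(\alpha_1,\dots,\alpha_k)$ form a \emph{graded Frobenius manifold}. This means that they satisfy the unit axiom and the WDVV equations, and vanish unless $\sum\deg\alpha_i=\hat c+k-3$. No convergence is assumed. They define a product $\star_{\mathbf t}$ on $H[[\mathbf t]]$, where $\mathbf t=(t_a)$ are the coordinates dual to a homogeneous basis $\{\phi_a\}$. The theory is \emph{generically semisimple} if this ring is reduced. We write $A=(H,\star_0)$ and denote its product by juxtaposition. The WDVV equations give
\begin{equation}\label{wdvv}
\langle\xi,\alpha,\beta,\epsilon\phi\rangle+\langle\xi,\alpha\beta,\epsilon,\phi\rangle
=\langle\xi,\alpha,\epsilon,\beta\phi\rangle+\langle\xi,\alpha\epsilon,\beta,\phi\rangle+\cdots,
\end{equation}
where $\xi$ is a list of insertions. The omitted terms are products of shorter correlators, and they are absent when $\xi$ has length one.

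Choose minimal homogeneous generators $y_1,\dots,y_n$ of $A$, of degrees $p_i>0$. Then $A=\CC[y]/I_0$ with $I_0\subset\mm^2$, where $\mm=(y_1,\dots,y_n)$. Let $\omega$ be the element of degree $\hat c$ with $\eta(\one,\omega)=1$, so that $\mm\omega=0$. Equation \eqref{wdvv} with $\alpha=\omega$ lets us move a factor between the other insertions of a four-point correlator, as long as they stay in $\mm$. Hence there is a linear functional
\[
\ell\colon\mm^3\to\CC,\qquad \ell(\alpha\beta\gamma)=\langle\alpha,\beta,\gamma,\omega\rangle\quad(\alpha,\beta,\gamma\in\mm),
\]
which vanishes outside degree $1$. If $g_1,g_2,\dots$ are homogeneous generators of $I_0$, we call $\big(\ell(y_jg_i)\big)_{i,j}$ the \emph{four-point matrix}.

\subsection{A-model: the FJRW axioms}\label{sec-A}
An invertible polynomial is a disjoint sum of \emph{atomic} ones \cite{KS}. These, and their transposes, are
\[
W=\sum_{i=1}^Nx_i^{a_i}x_{i+1},\qquad W^T=\sum_{j=1}^Nu_j,\qquad u_j=y_{j-1}y_j^{a_j},\qquad a_j\ge2.
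\]
For a \emph{chain} we set $x_{N+1}=y_0=1$; this includes the Fermat case $N=1$. For a \emph{loop}, $N\ge2$ and indices are cyclic. The chains omitted in \cite{HLSW} are those with $N\ge 2$ and $a_N=2$.

Let $W$ be invertible, with weights $q=E^{-1}(1,\dots,1)$, and put $J=\exp(2\pi\sqrt{-1}\,q)$. The state space is $H=\bigoplus_{\gamma\in G_W}H_\gamma$, and each sector $H_\gamma$ lies in a single degree \cite{FJR}. If $\gamma$ fixes only the origin, the sector is \emph{narrow} and has a generator $\one_\gamma$, with $\eta(\one_\gamma,\one_{\gamma^{-1}})=1$. The other sectors are \emph{broad}. The unit is $\one_J$. On a smooth genus zero $W$-curve whose $k$ markings have phases $\Theta^{(1)},\dots,\Theta^{(k)}\in[0,1)^N$, the coarse line bundles $L_j$ have degrees
\[
l_j=(k-2)q_j-\sum_{i=1}^k\Theta^{(i)}_j .
\]

\begin{definition}\label{axioms}
An \emph{A-model} for $W$ is a CohFT on $H$ with the following properties.
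\begin{enumerate}[label=(A\arabic*)]
\item Dimension: it is graded, with $\hat c=\sum(1-2q_j)$.
\item Integer degrees: $\Lambda_{0,k}$ vanishes unless all $l_j\in\ZZ$.
\item Concavity: if the insertions are narrow generators and $H^0(\bigoplus L_j)=0$ on every curve, then $\Lambda_{0,k}$ is the normalized pushforward of the top Chern class of $(R^1\pi_*\bigoplus L_j)^\vee$.
\item Index zero: if the insertions are narrow generators and $\pi_*\bigoplus L_j$, $R^1\pi_*\bigoplus L_j$ are vector bundles of equal rank, then $\Lambda_{0,k}$ is the degree of the Witten map.
\item Sums: if $W=W_1\oplus W_2$, it is a tensor product of A-models for $W_1$ and $W_2$.
\end{enumerate}
\end{definition}

FJRW theory is an A-model by \cite[Theorems 4.1.8 and 4.2.2]{FJR}. We use (A4) only as it is used in \cite{K}: with $k\le4$, $l_{j-1}=0$, $l_j=-2$, and all other degrees $-1$. The Witten map then has degree $-a_{j-1}$.

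We give $\alpha\in H_\gamma$ the \emph{bidegree} $(\gamma J^{-1},\deg\alpha)$. A monomial $y^r$ has bidegree
\[
\Big(\exp(2\pi\sqrt{-1}\,E^{-1}r),\ \sum_j(E^{-1}r)_j\Big).
\]
For every invertible $W$, the spaces $H$ and $\Jac(W^T)$ have the same dimension in each bidegree \cite{Kr,K}. The product of an A-model respects bidegrees, by (A1) and (A2).

Now let $W$ be atomic. Put $\nu(y^r)=q+E^{-1}r$, and let $\varphi=\prod u_j/\prod y_j^2$. This monomial spans the socle of $\Jac(W^T)$, and $\nu_j(\varphi)=1-q_j$. We call a monomial $\alpha$ \emph{narrow} if $\nu(\alpha)\in(0,1)^N$, and then write $[\alpha]$ for the narrow generator with phases $\nu(\alpha)$. The recursion $a_i\nu_i=r_i+1-\nu_{i+1}$, with $\nu_{N+1}=0$ for a chain, shows the following.
\begin{itemize}[leftmargin=*]
\item For a chain, all divisors of $\varphi$ are narrow.
\item For a loop, all divisors of $\varphi$ are narrow, except $\prod_{i\ \mathrm{odd}}y_i^{a_i-1}$ and $\prod_{i\ \mathrm{even}}y_i^{a_i-1}$ when $N$ is even.
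\end{itemize}

\subsection{B-model: Saito-Givental theory}\label{sec-B}
Let $f\in\CC[y_1,\dots,y_n]$ be quasihomogeneous of degree $1$ with an isolated singularity, and let $F=f+\sum s_a\phi_a$ be a homogeneous unfolding. Set $\deg z=1$. The Brieskorn lattice $\HH_F$ is the cokernel of $zd+dF\wedge$ in relative forms of top degree. It carries the operators $z\nabla_a=z\p_{s_a}+\phi_a$. Let $K_F$ be $z^{-n}$ times the higher residue pairing \cite{S2}. It is sesquilinear for $z\mapsto-z$, reduces to the residue pairing at $z=0$, and satisfies
\begin{equation}\label{flat}
z\p_{s_a}K_F(v,v')=K_F(z\nabla_av,v')-K_F(v,z\nabla_av').
\end{equation}
If $[d^ny]$ is given degree zero, $K_F$ lowers degrees by the socle degree of $\Jac(f)$. When all $s_a$ have positive degree we may, and do, work with polynomials in $s$ and $z$.

A \emph{good section} is a homogeneous splitting $\sigma\colon\Jac(f)\to\HH_f$ of reduction modulo $z$ such that $K_f$ takes values in $\CC$ on its image. A good section and a constant $\kappa\ne0$ determine a primitive form $\zeta$ of the universal unfolding, and a generically semisimple graded Frobenius manifold with ring $\Jac(f)$ \cite{S1,MSa,H,LLSS}. We use two properties of this construction.
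\begin{enumerate}[label=(B\arabic*)]
\item The flat coordinates are homogeneous, and $t_a=s_a+O(s^2)$.
\item The map $\phi_a\mapsto z\nabla_{\p/\p t_a}\zeta$ trivializes $\HH_F$. It carries $z\p_{t_a}+\phi_a\star_{\mathbf t}$ to $z\nabla_{\p/\p t_a}$ and $\eta$ to $K_F$. At $s=0$ it equals $\kappa\sigma$.
\end{enumerate}
For $f=W^T$, the \emph{standard good basis} is the monomial basis of $\Jac(W^T)$ given in \cite[Section 2.2]{HLSW}. It contains the divisors of $\varphi$ for each atomic summand and, for summands with $N\ge2$, the powers $y_j^{a_j-1}$.

Givental's formula \cite{G} defines a higher genus theory at the semisimple points. The \emph{Saito-Givental theory} of $(f,\zeta)$ is its value at the origin; the ancestor potential extends there by \cite{M}. As in \cite{HLSW,HPSV}, we pass from genus zero to all genera by Teleman's theorem.

\begin{theorem}[\cite{T}; see also \cite{CI}]\label{teleman}
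If the Frobenius manifold of a graded CohFT $\Lambda$ is generically semisimple, then the shift of $\Lambda$ by $\mathbf t$ is given by Givental's formula over the semisimple locus. In particular, if it is the Frobenius manifold of $(f,\zeta)$, then $\Lambda$ is the Saito-Givental theory of $(f,\zeta)$.
\end{theorem}

\section{Main results}\label{sec-main}

The first statement recognizes Saito-Givental theories among all graded CohFTs.

\begin{theorem}[Mirror criterion]\label{criterion}
Let $\Lambda$ be a graded CohFT, with ring $\CC[y_1,\dots,y_n]/I_0$ as in Section \ref{sec-cohft}. The following are equivalent.
\begin{enumerate}
\item $\Lambda$ is isomorphic, as a graded CohFT, to the Saito-Givental theory of a quasihomogeneous isolated singularity $f$ with some primitive form.
\item $\Lambda$ is generically semisimple and $I_0$ is generated in degrees less than $1$.
\item The four-point matrix has rank $n$.
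\end{enumerate}
In that case one can take $f\in\CC[y]$ of degree $1$ with Jacobian ideal $I_0$.
\end{theorem}

The implication (1)$\Rightarrow$(2) is clear, since $\p_if$ has degree $1-p_i$. We prove (3)$\Rightarrow$(1) in Section \ref{sec-recon} and (2)$\Rightarrow$(3) in Section \ref{sec-ss}.

We call $f$ \emph{indecomposable} if no graded change of coordinates turns it into a sum of polynomials in disjoint nonempty sets of variables.

\begin{proposition}\label{splitting}
Suppose $I_0$ is the Jacobian ideal of a polynomial $f=f_1\oplus\dots\oplus f_s\in\mm^3$ of degree $1$, with each $f_a$ indecomposable. The four-point matrix $(\ell(y_j\p_if))$ is invertible if and only if all $\ell(f_a)$ are nonzero. Any polynomial of degree $1$ with Jacobian ideal $I_0$ differs from $f$ by a graded change of coordinates.
\end{proposition}

Theorem \ref{main} follows at once from these two statements. The precise form of Theorem \ref{main-inv} is the following.

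\begin{theorem}[Axiomatic mirror theorem]\label{axiomatic}
Let $\Lambda$ be an A-model for an invertible polynomial $W$. There is an isomorphism $\Jac(W^T)\to H$, preserving bidegrees, that identifies $\Lambda$ with the Saito-Givental theory of $(W^T,\zeta)$. Here $\zeta$ is a constant multiple of the primitive form of the standard good basis.
\end{theorem}

\begin{remark}
Apart from Theorem \ref{teleman}, all our arguments are in genus zero, and Theorem \ref{criterion} also holds for graded Frobenius manifolds. In that form the bound in (2) is sharp. The Frobenius manifold of the Coxeter group $B_k$, $k\ge2$, is generically semisimple \cite{D}. Its ring is $\CC[y]/(y^k)$ with $\deg y=1/k$, so its relation has degree exactly $1$.
\end{remark}

\section{Reconstruction}\label{sec-recon}

\subsection{The quantum connection along the generators}
Fix a graded Frobenius manifold whose generators have degrees $p_i<1$. We restrict the quantum product to $t=\sum_{i=1}^nt_iy_i$. Since $\deg t_i=1-p_i>0$, it is polynomial in $t$. By the graded Nakayama lemma,
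\[
R:=(H[t],\star_t)=\CC[y,t]/I
\]
for a homogeneous ideal $I$. Let $\DD$ be the $\CC[z]$-algebra generated by commuting $t_i$ and commuting $Y_i$, with $[Y_i,t_j]=\delta_{ij}z$ and $\deg Y_i=p_i$. It acts on
\[
Q=H[t,z]\qquad\text{by}\qquad Y_i=z\p_{t_i}+y_i\star_t .
\]
On $\DD/z\DD=\CC[y,t]$ it induces the Poisson bracket with $\{y_i,t_j\}=\delta_{ij}$.

\begin{lemma}\label{basic}
The module $Q$ is generated by $\one$. Let $\II\subset\DD$ be the annihilator of $\one$.
\begin{enumerate}
\item $\II/z\II=I$, and $\{I,I\}\subset I$.
\item A homogeneous element of $I$ of degree less than $1$ has a unique homogeneous lift to $\DD$, and this lift lies in $\II$.
\item Homogeneous generators $g_i$ of $I_0$ lift to homogeneous generators
\begin{equation}\label{lifts}
\tilde g_i=g_i-\sum_jc_{ij}(y)\,t_j+O(t^2)
\end{equation}
of $I$, and $c_{ij}(0)=\ell(y_jg_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
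The unit generates $Q/zQ=R$, so it generates $Q$. Since $Q$ has no $z$-torsion, $\II/z\II=I$. For the same reason $z^{-1}[P,P']\in\II$ whenever $P,P'\in\II$. This proves (1). Part (2) follows because $z\DD$ has no elements of degree less than $1$.

The ring $R$ is free over $\CC[t]$, so $I/(t)I=I_0$, and lifts of generators generate. Write $g_i=\sum_ky_kh_k$ with $h_k\in\mm$, and evaluate polynomials using $\star_t$. Because $y_k\omega=0$ in $A$,
\[
c_{ij}(0)=\p_{t_j}\,\eta(g_i,\omega)\big|_{t=0}=\sum_k\langle y_j,y_k,h_k,\omega\rangle=\ell(y_jg_i).\qedhere
\]
\end{proof}

Setting $t=0$ in $\{\tilde g_i,\tilde g_j\}\in I$ gives an identity that we use several times:
\begin{equation}\label{bracket}
\sum_k\big(c_{ik}\,\p_kg_j-c_{jk}\,\p_kg_i\big)\in I_0 .
\end{equation}

\begin{lemma}\label{compare}
Suppose two graded Frobenius manifolds have the same Frobenius algebra. If there is a $\DD$-linear map $T\colon Q\to Q'$ equal to the identity at $t=0$, then all their correlators agree.
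\end{lemma}

\begin{proof}
Let $C_i$ and $C_i'$ be the matrices of $y_i\star_t$ in the two theories. Then $z\p_{t_i}T=TC_i-C_i'T$. Suppose $T\equiv1$ modulo $(t)^k$ for some $k\geq 1$. Modulo $(t)^k$, the right side is independent of $z$ and the left side is divisible by $z$. So both vanish, and $T\equiv1$ modulo $(t)^{k+1}$. Hence $T=1$ and $C_i=C_i'$.

Thus the correlators $\langle y_{i_1},\dots,y_{i_k},\alpha,\beta\rangle$ agree. These determine the others by \eqref{wdvv}: induct on the number of insertions, and then on the total degree of all but two chosen insertions. This is the reconstruction lemma of \cite{KM} and \cite[Lemma 6.2.6]{FJR}.
\end{proof}

\subsection{Recovering the Brieskorn lattice}
Together with Theorem \ref{teleman}, the next proposition proves (3)$\Rightarrow$(1) in Theorem \ref{criterion}.

\begin{proposition}\label{brieskorn}
Suppose the four-point matrix has rank $n$. Then $I=(t_i+\p_if)_{i=1}^n$ for an isolated singularity $f\in\mm^3$ of degree $1$. The Frobenius manifold is that of $(f,\zeta)$ for some primitive form $\zeta$.
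\end{proposition}

\begin{proof}
No column of the matrix vanishes, so all $p_j<1$ and Lemma \ref{basic} applies.

\medskip\noindent{\bf Step 1: the polynomial.}
The linear parts of the $\tilde g_i$ span $\bigoplus\CC t_j$. Hence $\CC[y]\to R$ is surjective. It is bijective because $R$ has dimension $n$. So $I=(t_i+F_i(y))_i$ with $\deg F_i=1-p_i$. The brackets $\p_jF_i-\p_iF_j$ lie in $I\cap\CC[y]=0$. Therefore $F_i=\p_if$ for a polynomial $f$ of degree $1$, and $I_0$ is its Jacobian ideal.

It follows that $f\in\mm^3$ and that its singularity is isolated. For each $i$, some $\p_jf$ contains a power $y_i^k$ with $k\ge2$. So $p_i<1/2$.

\medskip\noindent{\bf Step 2: the lattice.}
Let $F=f+\sum t_iy_i$. With $Y_i$ acting as $z\nabla_i$, we have
\[
\HH_F=\DD\Big/\sum_i\DD\,\big(t_i+\p_if(Y)\big),
\]
with generator $[d^ny]$. By Lemma \ref{basic}(1) and (2), the operators $t_i+\p_if(Y)$ generate $\II$. Hence $Q\cong\HH_F$, with $\one\mapsto[d^ny]$. Setting $t=0$ gives $H[z]\cong\HH_f$. Its restriction to $H=\Jac(f)$ is a homogeneous splitting $\sigma$.

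\medskip\noindent{\bf Step 3: the pairing.}
Define $K(v,v')=\eta(v(t,z),v'(t,-z))$ on $Q$. This pairing is perfect and satisfies \eqref{flat}. It has the same degree as $K_F$, since $\hat c$ is the socle degree of $A$. So $K_F(v,v')=K(Uv,v')$ for a $\DD$-linear endomorphism $U$ of degree zero. The degree zero part of $Q$ is $\CC\one$, and $\one$ generates $Q$. Hence $U$ is a scalar, necessarily nonzero. It follows that $\sigma$ is a good section. Choose $\kappa$ with $\kappa^2U=1$, and let $\zeta$ be the resulting primitive form. The Frobenius algebra of $(f,\zeta)$ is then $(A,\eta)$.

\medskip\noindent{\bf Step 4: the correlators.}
Choose the universal unfolding so that $y_1,\dots,y_n$ are among the $\phi_a$. Their parameters have degree greater than $1/2$, and every flat coordinate has degree at most $1$. By (B1), the flat coordinates of $F=f+\sum t_iy_i$ are therefore $t_1,\dots,t_n$, and zero in all other directions. By (B2), the module $Q'$ of the Frobenius manifold of $(f,\zeta)$ is isomorphic to $\HH_F$ by a map equal to $\sigma$ at $t=0$. Combining this with Step 2, we may apply Lemma \ref{compare}.
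\end{proof}

\section{Semisimplicity and splitting}\label{sec-ss}

\subsection{A reduced spectrum is smooth}
We now complete the proof of Theorem \ref{criterion}.

\begin{proposition}\label{smooth}
If a graded Frobenius manifold is generically semisimple and $I_0$ is generated in degrees less than $1$, then its four-point matrix has rank $n$.
\end{proposition}

\begin{proof}
For each $j$, some generator of $I_0$ contains a pure power of $y_j$. So $p_j<1$, and Lemma \ref{basic} applies.

We first show that $R$ is reduced. Extend $y_1,\dots,y_n$ to a homogeneous basis $\{\phi_a\}$ of $H$. The full quantum ring $\widehat R=H[[\mathbf t]]$ is a complete local ring. It is the quotient of $\CC[[\mathbf t]][\xi_a]$ by an ideal $\widehat I$, where $\xi_a\mapsto\phi_a$. The proof of Lemma \ref{basic}(1), applied to the full quantum connection, shows that $\{\widehat I,\widehat I\}\subset\widehat I$.

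By Nakayama's lemma, for each $a\notin\{1,\dots,n\}$ there is an element
\[
h_a=\xi_a-P_a(\xi_1,\dots,\xi_n,\mathbf t)\in\widehat I .
\]
The operators $\{h_a,\cdot\}$ descend to derivations of $\widehat R$, and $\{h_a,t_b\}=\delta_{ab}$ for $a,b\notin\{1,\dots,n\}$. By Zariski's lemma on derivations \cite[Theorem 30.1]{Mat}, $\widehat R$ is a power series ring in these $t_a$ over its quotient by them. That quotient is $H[[t_1,\dots,t_n]]$, which contains $R$. Since $\widehat R$ is reduced, so is $R$.

Thus $L=\Spec R\subset\CC^{2n}$ is a reduced variety of pure dimension $n$. It is connected, because all coordinates have positive degree. Let $\mathfrak u$ be the span of the homogeneous derivations of $\CC[y,t]$ that have negative degree and preserve $I$. This is a finite-dimensional Lie algebra, acting faithfully and nilpotently on the polynomials of degree at most $1$. It integrates to a unipotent algebraic group acting on $L$.

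The bracket has degree $-1$, so the Hamiltonian vector fields $\{\tilde g_i,\cdot\}$ lie in $\mathfrak u$. At a smooth point of $L$, the differentials $d\tilde g_i$ span a space of dimension $n$. Hence these vector fields span the tangent space, and the orbit of the point is open in $L$. Orbits of unipotent groups on affine varieties are closed, by the theorem of Kostant and Rosenlicht \cite{R}. So $L$ is a single orbit, and it is smooth at the origin. The linear parts $-\sum_jc_{ij}(0)t_j$ of its equations therefore have rank $n$.
\end{proof}

\subsection{Summands of the singularity}
Let $f\in\mm^3$ be an isolated singularity of degree $1$ with Jacobian ideal $I_0$. The $\p_jf$ form a basis of $I_0/\mm I_0$. Let $V$ be the space of polynomials $k$ of degree $1$ whose partial derivatives lie in $I_0$. For $k\in V$ write
\[
\p_ik=\sum_jm_{ij}\,\p_jf,\qquad \deg m_{ij}=p_j-p_i,\qquad M(k)=\big(m_{ij}(0)\big).
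\]
The matrix $M(k)$ depends only on $k$, and it commutes with $P=\mathrm{diag}(p_1,\dots,p_n)$.

\begin{lemma}\label{center}
Let $k\in V$.
\begin{enumerate}
\item If $M(k)$ is invertible, then $k$ and $f$ differ by a graded change of coordinates.
\item If $f$ is indecomposable, then $M(k)$ has only one eigenvalue.
\item If $f=\bigoplus f_a$, then $M(k)$ is block diagonal. Its $a$-th block is the matrix, relative to $f_a$, of the restriction of $k$ to the variables of $f_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M=M(k)$ and $w=\sum_{i,j}p_iy_im_{ij}\p_j$. This derivation has degree zero, and $wf=k$ by Euler's formula. For any polynomial $k'$,
\[
\p_i(wk')=w(\p_ik')+\sum_j\p_i(wy_j)\,\p_jk',\qquad \p_i(wy_j)\big|_{y=0}=(PM)_{ij}.
\]
Taking $k'=f$ shows that $w$ preserves $I_0$, and that $w(\p_if)\equiv\sum_j((1-P)M)_{ij}\p_jf$ modulo $\mm I_0$. So $w$ preserves $V$, and for $k'\in V$,
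\[
M(wk')=M(k')(1-P)M+PM\,M(k').
\]
By induction,
\begin{equation}\label{powers}
M(w^rf)=M^r\qquad(r\ge0).
\end{equation}

(1) The algebraic group of graded automorphisms of $\CC[y]$ preserving $I_0$ acts on $V$. We have just seen that every element of $V$ is $wf$ for some $w$ in its Lie algebra. So the orbit of $f$ is open. If $M(k)$ is invertible, then $k$ has Jacobian ideal $I_0$, and its orbit is open too. Two nonempty Zariski open subsets of $V$ meet.

(2) Let $f=\sum_\lambda f^\lambda$ be the decomposition into generalized eigenvectors of $w$ on $V$. Each $f^\lambda$ is a polynomial in $w$ applied to $f$. By \eqref{powers}, $M(f^\lambda)$ is the projection onto the generalized $\lambda$-eigenspace of $M$. If $M$ has two distinct eigenvalues, we replace $k$ by a suitable $f^\lambda$ and start again. So we may assume that $M$ is a projection different from $0$ and $1$.

Choose homogeneous coordinates that diagonalize the semisimple part of $w$. Its eigenvalue on $y_i$ is $p_i\lambda_i$ with $\lambda_i\in\{0,1\}$, and both values occur. Its eigenvalue on a monomial $y^r$ of degree $1$ is the weighted average $\sum r_ip_i\lambda_i$. Hence $f^0$ involves only variables with $\lambda_i=0$, and $f^1$ only those with $\lambda_i=1$. Since $M(f^0+f^1)=1$, part (1) shows that $f$ is decomposable.

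(3) Let a bar denote restriction to the variables of $f_a$. Let $y_i$ be a variable not in $f_a$ and $y_l$ a variable in $f_a$. Differentiate $\p_lk=\sum_jm_{lj}\p_jf$ with respect to $y_i$ and restrict. All $\overline{\p_i\p_jf}$ vanish, because $f\in\mm^3$. So $\p_l\overline{\p_ik}\in\overline{I_0}$. By Euler's formula, $\overline{\p_ik}\in\overline{\mm I_0}$. This says that $m_{ij}(0)=0$ whenever $y_j$ is a variable of $f_a$. The description of the diagonal blocks follows by restricting the formula for $\p_lk$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{splitting}]
The last assertion is Lemma \ref{center}(1). For the first, take $g_i=\p_if$ in \eqref{lifts}, and put
\[
v_i=\sum_jc_{ij}\p_j,\qquad k=\sum_ip_iy_i\,v_i(f).
\]
By \eqref{bracket}, $v_i(\p_jf)-v_j(\p_if)\in I_0$. So modulo $\mm I_0$,
\[
\p_jk\equiv p_jv_j(f)+\sum_ip_iy_i\,v_j(\p_if)=\sum_l(p_j+1-p_l)\,c_{jl}\,\p_lf\equiv\sum_lc_{jl}(0)\,\p_lf .
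\]
The last step uses that $c_{jl}(0)=0$ unless $p_j=p_l$. Thus $k\in V$, and $M(k)$ is the four-point matrix. By Lemma \ref{center} it is block diagonal, with a single eigenvalue $\lambda_a$ on the $a$-th block. It commutes with $P$. Summing over the variables of $f_a$, we get
\[
\ell(f_a)=\sum_ip_i\,\ell(y_i\p_if)=\lambda_a\sum_ip_i .\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Computation}\label{sec-comp}

In this section $W$ is atomic and $\Lambda$ is an A-model for $W$. We omit $W=x^2$, for which $H=\CC$. Write $\beta_j=u_j/y_j=y_{j-1}y_j^{a_j-1}$, and write $\theta_j=[y_j]$ when $y_j$ is narrow. Let $e_j$ be the $j$-th unit vector, and let $\rho_{ij}$ be the entries of $E^{-1}$.

\subsection{Products}
The results of this subsection are due to Krawitz \cite{K} and Acosta \cite{A}. We include proofs to show that only the axioms are used.

\begin{lemma}\label{products}
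If $\alpha$, $\alpha'$ and $\alpha\alpha'$ are narrow, then $[\alpha][\alpha']=[\alpha\alpha']$. If $y_j$ is narrow, with $j\ge2$ in the case of a chain, then $\theta_j^{a_j}=-a_{j-1}[\beta_{j-1}]$.
\end{lemma}

\begin{proof}
Each product lies in a narrow sector. Its coefficient is the degree zero class obtained by inserting the factors together with the dual generator. In the first case all $l_i=-1$, and (A3) gives $1$.

In the second case $\nu(y_j^{a_j})=\nu(\beta_{j-1})+e_j-e_{j-1}$. So $l_{j-1}=0$, $l_j=-2$, and the other degrees are $-1$. If $y_j^{a_j-1}$ is narrow, apply (A4) with the factors $\theta_j$ and $\theta_j^{a_j-1}$. Otherwise $a_j\ge3$, and we use the three narrow factors $\theta_j,\theta_j,\theta_j^{a_j-2}$. The ranks in (A4) do not jump on reducible curves. Indeed, if the node is narrow, then one component has all degrees $-1$. If not, it is broad exactly for $L_{j-1}$ and $L_j$, whose degrees on the two components are $(0,0)$ and $(-1,-1)$.
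\end{proof}

\begin{proposition}\label{ring}
If $W$ is not a chain with $a_N=2$, then $A\cong\Jac(W^T)$ as bigraded algebras.
\end{proposition}

\begin{proof}
Suppose first that all $y_j$ are narrow. By Lemma \ref{products}, evaluating $\beta_j$ or $\varphi$ at $\theta$ gives $[\beta_j]$ or $[\varphi]$, except for $\beta_N$ in a chain. For a loop one starts with two adjacent variables, so that all partial products are narrow. For a chain, $\beta_N(\theta)$ lies in a sector whose fixed locus is the $x_N$-axis, and this sector is zero. So the $\theta_j$ satisfy the Jacobi relations of $W^T$. The resulting map $\Jac(W^T)\to A$ is nonzero on the socle. It is therefore injective, and it is bijective by dimension.

The remaining polynomials are loops with $N=2$, where we may assume $a_2=2$. If $a_1=2$, the graded pieces of $A$ have dimensions $1,2,1$, and the pairing determines the ring. Let $a=a_1\ge3$. Lemma \ref{products} gives $\theta_1^{2a-2}=-2[\varphi]\ne0$. Thus $A$ is spanned by the powers of $\theta_1$ and an element $\xi$ in the sector of $\theta_1^{a-1}$ that is orthogonal to $\theta_1^{a-1}$. Since $\eta$ is nondegenerate, $\theta_1\xi=0$ and $\xi^2\ne0$. After scaling $\xi$, this is the Jacobi algebra of $W^T=y_1\xi^2-y_1^{2a-1}/4$, where $\xi=y_2+y_1^{a-1}/2$.
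\end{proof}

\subsection{Concave correlators}

\begin{lemma}\label{concave}
Suppose that $y_i$ divides $\varphi$, and that $y_i$, $y_j$, $\beta_j$, $\varphi/y_i$, $y_iy_j$ and $y_i\beta_j$ are narrow. Then
\[
\big\langle[y_i],[y_j],[\beta_j],[\varphi/y_i]\big\rangle=\rho_{ji}.
\]
\end{lemma}

\begin{proof}
Here $l_j=-2$ and the other degrees are $-1$. The product of $y_i$ with each of the other three monomials is narrow. So on a reducible curve the node is narrow, the component containing the first marking has all degrees $-1$, and the other component has degrees $l_1,\dots,l_N$. Thus (A3) applies.

Put $B(x)=x(1-x)$ and $\epsilon=\rho_{ji}$. The $j$-th phases of the insertions are $q_j+\epsilon$ and three numbers $\Theta_1,\Theta_2,\Theta_3$ with sum $2+q_j-\epsilon$. The three boundary points have a node with $j$-th phase $\Theta_r+\epsilon$. Chiodo's formula \cite{C}, in the form given in \cite[Section 6.1]{HLSW}, says that twice the correlator equals
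\[
B(q_j+\epsilon)-B(q_j)+\sum_{r=1}^3\big(B(\Theta_r)-B(\Theta_r+\epsilon)\big).
\]
This is $(\epsilon-2q_j\epsilon-\epsilon^2)+(\epsilon+2q_j\epsilon+\epsilon^2)=2\epsilon$.
\end{proof}

\begin{lemma}\label{nonzero}
Some genus zero correlator of $\Lambda$ with at least four insertions is nonzero. For the loop $x_1^2x_2+x_2^2x_1$, the correlator with seven insertions $\omega$ is nonzero.
\end{lemma}

\begin{proof}
Suppose $N\ge3$, or $W$ is a chain with $N=2$ and $a_2\ge3$. Then Lemma \ref{concave} applies with $(i,j)=(2,1)$, and $\rho_{12}\neq0$.

In the other cases we quote known concave correlators, whose values are fixed by (A3). For a Fermat polynomial, or a loop with $N=2$ and $a_1\ge3$, we have $\langle\theta_1,\theta_1,[u_1/y_1^2],\omega\rangle=q_1$ by \cite[Section 6.1]{HLSW}. For $x_1^2x_2+x_2^2x_1$, the seven-point correlator equals $2/27$; see \cite{FFJMR} and \cite[Appendix A]{HLSW}.

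Finally let $W=x_1^ax_2+x_2^2$. With narrow insertions, $L_2$ has no cohomology and $L_1$ is a $2a$-spin bundle. The class $\theta_1^r$ corresponds to the spin label $2r$. In $2a$-spin theory, $\langle2,2,2a-4,2a-2\rangle=1/(2a)$ for $a\ge3$, and $\langle2,2,2,2,2\rangle=1/8$ for $a=2$ \cite{JKV,PPZ}.
\end{proof}

\section{A proof of Theorem \ref{axiomatic}}\label{sec-proof}

Until the last subsection, $W$ is atomic and $W\ne x^2$. We give $z$ the common bidegree of the $u_j$, and $t_i$ the bidegree of $z/y_i$. By (A1) and (A2), all constructions of Section \ref{sec-recon} respect bidegrees.

\subsection{Preliminary facts about bidegrees}

\begin{lemma}\label{unique}
Suppose a monomial $y^r\ne y_j$ has the same bidegree as $y_j$. Then $a_j=2$, and one of the following holds:
\begin{itemize}
\item $W$ is a chain, $j=1$, and $y^r=y_2^{a_2}$;
\item $W$ is a loop, $N=2$, and $y^r=y_{j+1}^{a_{j+1}-1}$.
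\end{itemize}
\end{lemma}

\begin{proof}
We have $r-e_j=Eb$ for a nonzero $b\in\ZZ^N$ with $\sum b_i=0$. So $a_ib_i+b_{i+1}\ge-\delta_{ij}$, where $b_{N+1}=0$ for a chain. If $b_i<0$, then $b_{i+1}>0$ and
\[
b_i+b_{i+1}\ge(a_i-1)|b_i|-\delta_{ij}\ge0 .
\]
These pairs of indices are disjoint, and all other entries of $b$ are nonnegative. So equality holds for each pair, and the other entries vanish. Hence $a_j=2$ and $b=e_{j+1}-e_j$, which gives $y^r=y_{j+1}^{a_{j+1}}/y_{j-1}$. This is a monomial only in the two cases listed.
\end{proof}

If $W$ is a chain with $a_1=2$, then $y_1$ is not a minimal generator. In that case we eliminate it by the substitution $y_1=-y_2^{a_2}/2$, which solves $\p_1W^T=0$. This amounts to splitting off a square. It replaces $u_1+u_2$ by $-y_2^{2a_2}/4$, and it commutes with taking the other first derivatives of $W^T$. We write $S$ for the set of indices of the remaining variables. In all other cases $S=\{1,\dots,N\}$.

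For $i\in S$ we have $\deg t_i>1/2$. So lifts \eqref{lifts} of degree at most $1$ contain no terms of order two in $t$.

\subsection{The ring of a chain with a variable of weight $1/2$}

\begin{proposition}\label{half}
If $W$ is a chain with $a_N=2$, then $A\cong\Jac(W^T)$ as bigraded algebras.
\end{proposition}

\begin{proof}
Put $m=N-1$, $h=u_1+\dots+u_m$ and $h'=h|_{y_m=0}$, so that $W^T=h+y_my_N^2$. The Milnor numbers $\mu$ of $h$ and $\mu'$ of $h'$ satisfy $\mu+\mu'=a_1\cdots a_m$.

Write $H=H^+\oplus H^-$, where $H^+$ is the sum of the sectors with $\gamma_N=-1$. These correspond to the parts of $\Jac(W^T)$ that are even and odd in $y_N$. Thus $H^+$ is spanned by the $[\alpha]$ with $\alpha\mid\varphi$, and $H^-$ has the bigraded dimensions of $y_N\Jac(h')$. By (A2), a nonzero correlator has an even number of insertions from $H^-$. So $H^+$ is itself a graded Frobenius manifold.

By Lemma \ref{products}, its ring $A^+$ is generated by $\theta_1,\dots,\theta_m$, which satisfy $\p_ih=0$ for $i<m$. Also $u_m(\theta)=0$, since it has degree $1$ and lies in $H_J=\CC\one$. These relations define an algebra of dimension $\mu+\mu'$, so
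\[
A^+=\CC[y_1,\dots,y_m]/(\p_1h,\dots,\p_{m-1}h,\ y_m\p_mh).
\]

We claim that $H^-$ is a cyclic $A^+$-module annihilated by $\theta_m$. This is clear if $\mu'=1$, that is, if $m=1$, or if $m=2$ and $a_1=2$. We exclude these cases in Steps 1--3, where we apply Lemma \ref{basic} to $H^+$. Its minimal generators are indexed by $S^+=S\setminus\{N\}$. If $a_1=2$, we set $t_1=0$ and eliminate $y_1$ as above. The equation $\theta_1=-\theta_2^{a_2}/2$ then also holds for $\star_t$, because it has degree $1/2$.

\medskip\noindent{\bf Step 1: the shape of the relations.}
By Lemma \ref{unique}, the relation $\p_ih$, for $i\in S^+$ and $i<m$, lifts to $\p_ih-c_it_i$ with $c_i\in\CC$. The elements $\p_i\p_{i+1}h$ are nonzero in $A^+$, so \eqref{bracket} shows that all $c_i$ have a common value $c$. Again by Lemma \ref{unique}, the last relation lifts to
\[
y_m(\p_mh-ct_m)-\sum_{j\in S^+}v_jy_jt_j,\qquad v_j\in\CC .
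\]
Its first term Poisson commutes with each $\p_ih-ct_i$. So the vector field $v=\sum v_jy_j\p_j$ satisfies $v(\p_ih)=0$ in $A^+$ for $i<m$.

Each of these $\p_ih$ has two terms, which are nonzero in $A^+$ and add up to zero. So the two terms have the same weight for $v$. Hence all monomials of $h$ have the same weight $w$, which means $v_j=wp_j$. In the quantum ring $R^+=H^+[t]$ we therefore have
\[
\sum_{j=1}^mE_{ij}u_j=y_i\p_ih=c\,t_iy_i+\delta_{im}\,w\sum_{k\in S^+}p_kt_ky_k\qquad(1\le i\le m).
\]
Since $E$ is triangular, this gives
\begin{equation}\label{uj}
u_j=\sum_{i\in S^+}\big(c\rho_{ji}+wp_i\rho_{jm}\big)t_iy_i\qquad(1\le j\le m).
\end{equation}

\medskip\noindent{\bf Step 2: the constants.}
In $R^+$ we have $\beta_j=[\beta_j]+\sum_it_i\alpha_i$ for some $\alpha_i\in H^+$. The bidegree of $\alpha_i$ is that of $y_i/y_j$, and $H^+$ is spanned by monomials. By Lemma \ref{unique}, $\alpha_i=0$ for $i\ne j$. So for $i\ne j$, the coefficient of $t_i$ in $\eta(u_j,[\varphi/y_i])$ is the correlator of Lemma \ref{concave}. Whenever that lemma applies, \eqref{uj} gives
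\[
(c-1)\rho_{ji}+wp_i\rho_{jm}=0 .
\]
For a chain, $\rho_{ji}=(-1)^{i-j}/(a_j\cdots a_i)$ if $j\le i$, and $\rho_{ji}=0$ otherwise. If $m\ge3$, take $(i,j)=(2,1)$ and $(3,1)$. The two equations are independent, because $\rho_{12}$ and $\rho_{13}$ have opposite signs. If $m=2$, then $a_1\ge3$, and we take $(i,j)=(2,1)$ and $(1,2)$. These are independent because $\rho_{21}=0$. In both cases $c=1$ and $w=0$.

\medskip\noindent{\bf Step 3: the module.}
Eliminating $t_i=\p_ih$ for $i<m$, we obtain
\[
R^+=\CC[y_i\ (i\in S^+),\ t_m]\big/\big(y_m(\p_mh-t_m)\big).
\]
This ring is reduced and has two irreducible components, $t_m=\p_mh$ and $y_m=0$. Their degrees over $\CC[t]$ are $\mu$ and $\mu'$. So $R^+\otimes_{\CC[t]}\CC(t)$ is a product of two fields of these degrees. Since $m\geq 2$, we have $\mu'<a_1\cdots a_{m-1}$, and hence $\mu'<\mu$.

Now $H^-[t]$ is a graded $R^+$-module that is free of rank $\mu'$ over $\CC[t]$. Over $\CC(t)$, it must be a one-dimensional vector space over the second field. So $y_m$ annihilates $H^-[t]$, which is a module of rank one over the polynomial ring $R^+/(y_m)$. The $t_i$ are a system of parameters of this ring, and they form a regular sequence on $H^-[t]$. By the Auslander-Buchsbaum formula, $H^-[t]$ is free of rank one. Setting $t=0$ proves the claim.

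\medskip\noindent{\bf Step 4: the ring.}
Let $\theta_N$ be a homogeneous generator of $H^-$. It has the lowest degree in $H^-$, so it has the bidegree of $y_N$. Its square lies in the narrow sector spanned by $[\beta_m]$. The square is nonzero, because $\eta$ is nondegenerate on $H^-=A^+\theta_N$. After scaling, $\theta_N^2=-a_m[\beta_m]$. Together with $\theta_m\theta_N=0$ and the relations of $A^+$, this gives all the Jacobi relations of $W^T$. We obtain a surjection $\Jac(W^T)\to A$ between spaces of equal dimension.
\end{proof}

\subsection{The four-point matrix of an atomic polynomial}
By Propositions \ref{ring} and \ref{half}, we may now identify $A$ with $\Jac(f)$. Here $f\in\mm^3$ is $W^T$ written in the variables indexed by $S$.

\begin{lemma}\label{determine}
Two graded Frobenius manifolds on $H$ that satisfy \textup{(A2)}, have the same Frobenius algebra $\Jac(f)$, and have the same ideal $I$, are equal.
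\end{lemma}

\begin{proof}
The ideal $I$ is generated in degrees less than $1$. By Lemma \ref{basic}, it determines $\II$. So there is a $\DD$-linear isomorphism $T\colon Q\to Q'$ with $T\one=\one$. At $t=0$ it is the identity modulo $z$. For $k>0$, the coefficient of $z^k$ in $T|_{t=0}$ preserves sectors and lowers degrees by $k$. It vanishes, because each sector lies in a single degree. Now apply Lemma \ref{compare}.
\end{proof}

\begin{proposition}\label{atomic}
For any A-model of $W$, we have $I=(t_i+\p_i\tilde f)_{i\in S}$, where $\tilde f$ is obtained from $f$ by a linear change of variables that preserves bidegrees.
\end{proposition}

\begin{proof}
Consider the lifts $\p_if-\sum_jc_{ij}t_j$. The polynomial $y_ic_{ij}$ has the bidegree of $y_j$.

Suppose first that $W$ is not a two-variable loop with an exponent equal to $2$. Lemma \ref{unique} gives $c_{ij}=c_i\delta_{ij}$ with $c_i\in\CC$. Each $\p_i\p_{i+1}f$ is a nonzero combination of standard basis elements. So \eqref{bracket} shows that all $c_i$ are equal.

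For a two-variable loop with $a_1>a_2=2$, one more entry $c_{12}=c'y_1^{a_1-2}$ is allowed. Equation \eqref{bracket} becomes
\[
(c_1-c_2)(a_1y_1^{a_1-1}+2y_2)+2c'y_1^{a_1-1}=0\quad\text{in }A,
\]
so $c_1=c_2$ and $c'=0$.

In both situations $I=(\p_if-ct_i)_i$ for a constant $c$. If $c=0$, then by Lemma \ref{determine} the Frobenius manifold is the trivial one, whose potential is cubic. This contradicts Lemma \ref{nonzero}. So $c\ne0$, and we take $\tilde f=-f/c$, which is a rescaling of $f$.

It remains to treat $W=x_1^2x_2+x_2^2x_1$. Here $y_1$ and $y_2$ have the same bidegree, and after a linear change we may assume $f=(y_1^3+y_2^3)/3$. Equation \eqref{bracket} gives $I=(y_1^2-c_1t_1,\ y_2^2-c_2t_2)$. Suppose that $c_2=0$. The same ideal occurs for the tensor product of a suitably scaled $3$-spin theory on $\CC[y_1]/(y_1^2)$, with $c_1=0$ allowed, and the topological field theory on $\CC[y_2]/(y_2^2)$. That product satisfies (A2), which for this $W$ follows from (A1). Its correlator with seven insertions $\omega$ vanishes, because $y_2^7=0$. This contradicts Lemmas \ref{determine} and \ref{nonzero}. So $c_2\ne0$, and likewise $c_1\ne0$. We take $\tilde f=-y_1^3/(3c_1)-y_2^3/(3c_2)$.
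\end{proof}

\subsection{Sums of atomic polynomials}
Let $W$ be any invertible polynomial. By (A5), $\Lambda$ is a tensor product of A-models of atomic polynomials. The product of forgetful maps
\[
\Mbar_{0,3+k+l}\to\Mbar_{0,3+k}\times\Mbar_{0,3+l}
\]
is birational. By the unit axiom, the quantum ring of a tensor product at $t\otimes\one+\one\otimes t'$ is therefore the tensor product of the quantum rings at $t$ and $t'$.

Hence $I=(t_i+\p_i\tilde f)_i$, where $\tilde f$ is the sum of the polynomials given by Proposition \ref{atomic}. In particular the four-point matrix has full rank. By Proposition \ref{brieskorn} and Theorem \ref{teleman}, $\Lambda$ is a Saito-Givental theory of $\tilde f$, for a good section that preserves bidegrees. After restoring the squares and changing variables, again preserving bidegrees, we may replace $\tilde f$ by $W^T$.

Only one splitting $\Jac(W^T)\to\HH_{W^T}$ preserves bidegrees. Indeed, the difference of two such splittings is a sum of terms $z^kT_k$ with $k>0$, where $T_k$ preserves sectors and lowers degrees; so it vanishes. The standard monomial basis defines such a splitting. Our good section is therefore the standard one. This proves Theorems \ref{axiomatic} and \ref{main-inv}.\qed

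\end{document}
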